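# A positive proportion of non-vanishing central $L$-values on orthogonal groups of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $m\ge3$ be odd, and order the holomorphic cuspidal Hecke eigenforms $F$ on $\mathrm{SO}(m,2)$ by weight. We prove unconditionally that the standard $L$-function, of degree $m+1$, is non-zero at the central point for at least $1/(m+2)$ of the forms of even weight. This is a natural density, with no harmonic weights, and the Satake parameters at finitely many primes may be prescribed. In particular, at least one fifth of the Siegel eigenforms of degree two and even weight have non-zero central spinor $L$-value. The main step is a twisted second moment formula with a power saving in every rank.

## 1. Introduction

### 1.1. Results

Let $m\ge3$ be odd and put $n=m+2=2r+1$. Let $V$ be any quadratic space over $\mathbb Q$ of signature $(m,2)$, with $Q(x)=\frac12(x,x)$. Put $G=\mathrm{SO}(V)$, and let $D$ be the product of the primes at which $G$ is not split. After a positive rescaling of $Q$, which does not change $G$, the space $V$ contains a maximal even lattice $\Lambda$ of determinant $2D$. One can have $D=1$ when $m\equiv1,3\pmod 8$.

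Let $\Gamma$ be the stabiliser of $\Lambda$ in $G(\mathbb Q)^+=G(\mathbb Q)\cap G(\mathbb R)^0$. Let $\mathcal B_l$ be an orthonormal Hecke eigenbasis of the holomorphic cusp forms of weight $l$ for $\Gamma$. For $F\in\mathcal B_l$, the standard $L$-function $L(s,F)$ has degree $m+1$, centre $1/2$ and root number $(-1)^l$.

Let $t_p(F)$ be the real vector of elementary symmetric functions of the numbers $x_i+x_i^{-1}$, where the $x_i$ are the Satake parameters of $F$ at $p$. For a finite set $S$ of primes put $t_S=(t_p)_{p\in S}$, and let $\mu_S$ be the Plancherel probability measure in these coordinates. Densities are defined by counting the forms of weight $l\le K$ and letting $K\to\infty$.

**Theorem 1.**

(a) Among the forms of even weight, those with $L(\frac12,F)\neq0$ have lower density at least $\dfrac1{m+2}$.

(b) Among the forms of odd weight, those with $L'(\frac12,F)\ne0$ have lower density at least $1-\Big(\dfrac{m+1}{m+2}\Big)^3$.

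(c) The forms with $\operatorname{ord}_{s=1/2}L(s,F)>j$ have upper density $O_m(j^{-2})$.

(d) If we also require $t_S(F)\in\mathcal N$ for a given open set $\mathcal N$, then (a) and (b) hold with the bounds multiplied by $\mu_S(\mathcal N)$.

For $m=3$ and $D=1$ we have $\Gamma=\mathrm{Sp}_4(\mathbb Z)/\{\pm1\}$, and $L(s,F)$ is the spinor $L$-function. Thus at least $1/5$ of the Siegel eigenforms of even weight have analytic rank $0$, and at least $61/125$ of those of odd weight have analytic rank $1$.

**Corollary 2.** Let $\mathcal K'\subset G(\mathbb A_f)$ be any compact open subgroup. There are $\gg K^{m+1}$ linearly independent holomorphic cuspidal eigenforms of level $\mathcal K'$ and even weight at most $K$ whose partial standard $L$-function is non-zero at $1/2$. This is a positive proportion of all such forms.

Since $\mathrm O(V)=G\times\{\pm1\}$, the corollary covers all the spaces of even weight considered by Tsuzuki [T] for odd $m$.

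### 1.2. Earlier work

For $\mathrm{GL}_2$, Iwaniec and Sarnak [IS] obtained the proportion $1/2$, and Kowalski, Michel and VanderKam [KMV] treated derivatives. Positive proportions are also known for families derived from $\mathrm{GL}_2$, such as symmetric squares and Rankin–Selberg products; see [BF, WW2] for recent results. For $\mathrm{GL}_3$ they are known with harmonic weights [HLX, WW1]. In arbitrary rank there are moment and non-vanishing theorems of Jana–Nunes [JN] and Yang [Yg], which do not give positive proportions.

For Siegel forms of degree two, Blomer [B] computed the first two moments with the weights $|a_F(I)|^2/\|F\|^2$. He obtained a weighted proportion $\gg1/\log l$. His count of $l^{3-\varepsilon}$ forms requires an unproved zero-free region for the adjoint $L$-function. Blomer and Das [BD] recently obtained simultaneous non-vanishing for at least one form in each large even weight.

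For general $m$, Tsuzuki [T] computed a first moment weighted by Bessel periods. When its main term is non-zero, it gives one non-vanishing value in each large admissible weight. His result with prescribed Satake parameters [T, Corollary 1.5] depends on two unproved hypotheses, and he raises the problem of the second moment.

To my knowledge, Theorem 1 is the first positive-density result for any of these families, including $m=3$, and the first for groups of unbounded rank. Unlike [B] and [T], we average over the weight, and we make no assertion about Bessel periods.

### 1.3. Method

We integrate the holomorphic pre-trace formula against a compactly supported function. This gives each form a weight in $[0,1]$, so a weighted lower bound is also an unweighted one.

After averaging over $l\asymp K$, each rational isometry contributes a polynomial in $1/K$ and a remainder of order $K^{-n}$ (§4). A counting theorem (§3) shows that the remainders are summable for $L(\frac12+s)^2$ when $\Re s>(n-1)/2$. At that abscissa the gamma factors have size $K^{n-1}$, which leaves a saving of $K^{-1}$.

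We remove the polynomial terms by a differential operator in $K$. The functional equation and the maximum principle then carry the saving to $s=0$ (§5). Tsuzuki uses convexity similarly for his first moment, and our two-variable version follows the multiple Dirichlet series method [DGH]. The mollifier calculation (§6) follows [KMV] and [CS]. We use neither the Ramanujan conjecture nor Arthur's classification.

Implied constants may depend on $\Lambda$, on fixed compact sets and test functions, and on small parameters $\varepsilon,\eta>0$.

## 2. Preliminaries and the moment theorem

### 2.1. Standard facts

**(F1) Hecke algebras** [Sa, Ma]. Let $\mathcal K=\prod_p\mathrm{SO}(\Lambda_p)$ have volume $1$. Strong approximation gives $G(\mathbb A_f)=G(\mathbb Q)^+\mathcal K$. Put $\nu_p=r$ for $p\nmid D$ and $\nu_p=r-1$ for $p\mid D$.

The double cosets at $p$ are indexed by $\kappa_1\ge\dots\ge\kappa_{\nu_p}\ge0$, where $(\Lambda_p+\gamma\Lambda_p)/\Lambda_p\cong\bigoplus\mathbb Z/p^{\kappa_i}$. The volume of such a double coset lies between $p^{\sum(n-2i)\kappa_i}$ and a constant multiple of this number.

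The Satake transform $h\mapsto\hat h$ identifies the local Hecke algebra with the Laurent polynomials in $x_1,\dots,x_{\nu_p}$ invariant under permutations and inversions. Functions supported on $\sum\kappa_i\le k$ correspond to polynomials of degree at most $k$, where $\prod x_i^{a_i}$ has degree $\sum|a_i|$. We write $\hat h(F)$ for the eigenvalue of $h$ on $F$. It is real if $h$ is real, and $|\hat h(F)|\le\|h\|_1$. The Euler factors are
$$L_p(s)=\prod_{i\le\nu_p}(1-x_ip^{-s})^{-1}(1-x_i^{-1}p^{-s})^{-1},$$
multiplied by $(1-p^{-s-1/2})^{-1}$ if $p\mid D$.

**(F2) Plancherel measure** [Ma, Ch. V]. We have $h(1)=\int\hat h\,d\mu$ and $\|h\|_2^2=\int|\hat h|^2d\mu$. Here $\mu=\bigotimes\mu_p$, and $\mu_p$ is a probability measure on the torus $|x_i|=1$. For $p\nmid D$, it is invariant under $x\mapsto-x$ and equals $1+O(1/p)$ times the Weyl measure of $\mathrm{USp}(2r)$. For $p\mid D$, our scaling of $Q$ puts us in Macdonald's standard case: in the relevant rank-one tree, the base vertex has valency $p^2+1$ and its neighbours have valency $p+1$.

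**(F3) Functional equation.** Put
$$\mathfrak g(s)=\Big(\frac{\sqrt D}{(2\pi)^r}\Big)^s\prod_{j=1}^{r-1}\frac{\Gamma(j+s)}{\Gamma(j)}\prod_{j=1}^r\Big(1-\frac{s^2}{j^2}\Big),\qquad \xi_F(s)=\mathfrak g(s)\frac{\Gamma(l-r+1+s)}{\Gamma(l-r+1)}L(\tfrac12+s,F).$$
For $l>l_0:=2n^2+1$, the function $\xi_F$ is entire of finite order, and $\xi_F(-s)=(-1)^l\xi_F(s)$.

This follows from the doubling method; see [LR] and [Ya, §9] for the local factors, functional equation and poles, and [GL] for finite order. The polynomial in $\mathfrak g$ serves only to remove the possible poles. The archimedean root number is $(-1)^{l+(r-1)(r-2)/2}$. Each $p\mid D$ contributes $-1$, and by Hilbert reciprocity the number of such primes has the parity of $(r-1)(r-2)/2$.

**(F4) Kernel and dimension** [Go, FK, GHS]. Let $\mathbb D$ be a component of $\{z=[Z]:(Z,Z)=0,\ (Z,\bar Z)<0\}$, with invariant measure $dz$. Forms of weight $l$ are homogeneous of degree $-l$ in $Z$. We normalise $(Z,\bar Z)=-2$ and put $\psi_g(z)=-\frac12(gZ,\bar Z)$.

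There is a polynomial $d_l$ of degree $m$ such that $\#\mathcal B_l\sim d_l\operatorname{vol}(\Gamma\backslash\mathbb D)$ and, for $l>l_0$,
$$\sum_{F\in\mathcal B_l}\hat h(F)|F(Z)|^2=d_l\sum_{\gamma\in G(\mathbb Q)^+}h(\gamma)\psi_\gamma(z)^{-l}.\tag{2.1}$$
For $g\in G(\mathbb R)^0$ we have $|\psi_g(z)|\ge1$. For $z$ in a compact set we also have $|\psi_g(z)|\gg\|g\|$.

**(F5) Rational flags** [FMT]. Identify $\Lambda$ with $\mathbb Z^n$, with its Euclidean norm. For a rational subspace $U$, let $H(U)$ be the covolume of $\Lambda\cap U$. Then $\sum_UH(U)^{-b}$ converges for $b>n$. For flags $U_0\subset U$ of dimensions $0<d_0<d<n$, the sum $\sum H(U_0)^{-a}H(U)^{-b}$ converges for $a>d$ and $b>n-d_0$. This is Godement's criterion for Eisenstein series on $\mathrm{GL}_n$.

### 2.2. Hecke functions

For a finite abelian group $A=\bigoplus\mathbb Z/a_i$ with $a_{i+1}\mid a_i$, put $e(A)=\prod a_i^{i-1}$. For a rational isometry $\gamma$, put
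$$A_\gamma=(\Lambda+\gamma\Lambda)/\Lambda,\qquad N(\gamma)=|A_\gamma|,\qquad e(\gamma)=e(A_\gamma).$$
By (F1),
$$N(\gamma)^me(\gamma)^{-2}\le\operatorname{vol}(\mathcal K\gamma\mathcal K)\ll N(\gamma)^{m+\varepsilon}e(\gamma)^{-2}.\tag{2.2}$$

Say that $h$ has *level* $a$ if, for every $p$, the degree of $\hat h$ in the variables at $p$ is at most $v_p(a)$. Write $\|\hat h\|_\infty$ for the supremum on the unit tori. Levels multiply under convolution. The $a$-th Dirichlet coefficients of $L(s)$ and $1/L(s)$ have level $a$ and supremum $O(a^\varepsilon)$.

If $h$ has level $a$, then (F1), (F2) and (2.2) give
$$|h(\gamma)|\le\|\hat h\|_\infty\,e(\gamma)N(\gamma)^{-m/2}\,\mathbf 1_{N(\gamma)\mid a}.\tag{2.3}$$

**Lemma 2.1.** Let $f$ be a compactly supported Hecke function. When all variables have real part greater than $1/2$,
$$\int\hat f\,\frac{\prod_iL(\frac12+\alpha_i)}{\prod_jL(\frac12+z_j)}\,d\mu=\mathcal A_f(\alpha;z)\,\frac{\prod_{i<i'}\zeta(1+\alpha_i+\alpha_{i'})\prod_{j\le j'}\zeta(1+z_j+z_{j'})}{\prod_{i,j}\zeta(1+\alpha_i+z_j)}.$$
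Here $\mathcal A_f$ is holomorphic and bounded when all real parts exceed $-1/8$. If there are equally many $\alpha_i$ and $z_j$, then $\mathcal A_f(0;0)=\int\hat f\,d\mu$.

*Proof.* Each local integral is holomorphic and bounded in the stated region. At a large prime, expand it in $X_i=p^{-1/2-\alpha_i}$ and $Y_j=p^{-1/2-z_j}$. The terms of odd degree vanish by (F2). On $\mathrm{USp}(2r)$, the characters of $\mathrm{Sym}^2$ and $\wedge^2$ have means $0$ and $1$. So the local integral is
$$1+\sum_{i<i'}X_iX_{i'}+\sum_{j\le j'}Y_jY_{j'}-\sum_{i,j}X_iY_j+O(p^{-3/2}).$$
This proves the first claim. For the second, set $z=\alpha$, which makes both quotients equal to $1$. ∎

### 2.3. The moment theorem

Fix a non-zero $\varphi\in C_c^\infty(\mathbb D)$ with $\varphi\ge0$ and $\sum_{\gamma\in\Gamma}\varphi(\gamma z)\le1$. Then
$$w_F:=\int_{\mathbb D}\varphi(z)|F(Z)|^2dz\in[0,1].$$
Let $W$ be smooth and supported in $[1,2]$. Put $\widetilde W(v)=\int W(x)x^{v-1}dx$ and
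$$\langle a_F\rangle_K=\Big(\int\varphi\Big)^{-1}\sum_{l>l_0}\frac{W(l/K)}{l\,d_l}\sum_{F\in\mathcal B_l}w_F\,a_F.$$
We write $\|W\|$ for a $C^k$-norm whose order is large enough in terms of $n$.

For $\alpha=(\alpha_1,\dots,\alpha_k)$ put $\alpha_*=\sum\alpha_i$ and
$$\mathcal I_f(\alpha)=\widetilde W(\alpha_*)\prod_i\mathfrak g(\alpha_i)\int\hat f\,\prod_iL(\tfrac12+\alpha_i)\,d\mu,$$
continued meromorphically by Lemma 2.1.

**Theorem 3.** Let $f=\sum_{q\le R}f_q$, where $f_q$ has level $q$ and $\|\hat f_q\|_\infty\le q^{-1/2}$. For every $\varepsilon>0$, uniformly for $\alpha,\beta$ in a neighbourhood of $0$ depending on $\varepsilon$,
$$\langle\hat f(F)\xi_F(\alpha)\rangle_K=K^\alpha\mathcal I_f(\alpha)+O(R^{m+1+\varepsilon}K^{-1+\varepsilon}),$$
$$\langle\hat f(F)\xi_F(\alpha)\xi_F(\beta)\rangle_K=\sum_\pm K^{\pm(\alpha+\beta)}\mathcal I_f(\pm\alpha,\pm\beta)+O(R^{(m+1)/2+\varepsilon}K^{-1+\varepsilon}).$$
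At $\alpha+\beta=0$ the main term is defined by continuity.

## 3. Counting rational isometries

For $g\neq1$, let $s_1\ge\dots\ge s_d>0$ be the non-zero singular values of $1-g$, and put
$$\varpi(g)=\frac{s_d^{\,d-n}}{s_1\cdots s_d}.$$
On compact sets we have $\varpi(g)\gg1$.

**Proposition 3.1.** Let $\Omega\subset\mathrm O(V_{\mathbb R})$ be compact and let $\varepsilon>0$. Then
$$\sum_{\substack{\gamma\in\mathrm O(V)(\mathbb Q)\cap\Omega\\ 1\le\operatorname{rank}(1-\gamma)\le n-1}}\frac{e(\gamma)\varpi(\gamma)}{N(\gamma)^{n-1+\varepsilon}}<\infty .$$
The sum over elements with $\operatorname{rank}(1-\gamma)=n$ converges if the exponent is replaced by $n+\varepsilon$.

### 3.1. Wall's parametrisation

Let $U\subset V$ be a rational subspace of dimension $d$. Put $M=\Lambda\cap U$, $M^*=\operatorname{Hom}(M,\mathbb Z)$ and $H=H(U)$. Call a rational bilinear form $B$ on $U$ *admissible* if it is non-degenerate and $B(u,u)=Q(u)$. We regard $B$ as the map $U\to U^*$, $u\mapsto B(\cdot,u)$.

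In a Euclidean orthonormal basis, $B=B_0+\omega$ with $\omega$ skew-symmetric and $\|B_0\|\ll1$. Define
$$\Sigma=M^*+BM,\qquad A(B)=\Sigma/BM,\qquad\tau(B)=[\Sigma:M^*],\qquad\delta(B)=\det(1+\omega)\ge1.$$
Since $\|(1+\omega)^{-1}\|\le1$, we have $\|(1+\omega)^{-1}B\|\ll1$. Hence
$$|A(B)|=\tau H^2|\det B|\ll\tau H^2\delta.\tag{3.1}$$

Given $\gamma$, put $T=1-\gamma$ and $U=TV$. Following Wall [Wa], define $B(u,Tx)=(u,x)$. This is well defined because $\ker T=U^\perp$, and it is admissible. We have $T=B^{-1}\circ\mathrm{res}$, where $\mathrm{res}(x)=(\cdot,x)|_U$. So the pair $(U,B)$ determines $\gamma$.

The lattice $\mathrm{res}(\Lambda)$ has index at most $2D$ in $M^*$. Therefore $A_\gamma\cong(M+T\Lambda)/M$ embeds in $A(B)$ with bounded index.

The singular values of $B^{-1}$ are comparable to $s_1,\dots,s_d$. For $\gamma\in\Omega$, both $B^{-1}(1+\omega)$ and its inverse are bounded. Thus the singular values of $1+\omega$ are comparable to the $s_i^{-1}$. They are at least $1$, and those exceeding $1$ occur in pairs, so $s_d^{-1}\ll\delta^{1/2}$. We conclude that, for $\gamma\in\Omega$,
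$$e(\gamma)\le e(A(B)),\qquad N(\gamma)\asymp\tau H^2\delta,\qquad\varpi(\gamma)\ll\delta^{(n-d+2)/2}.\tag{3.2}$$

For an admissible form in dimension $d$, put
$$\mathfrak w_\varepsilon(B)=e(A(B))\,\tau^{-d-\varepsilon}\,\delta^{-(d-3/2)-\varepsilon}.$$
By (3.2), each summand in Proposition 3.1 is
$$\ll H^{-2(n-1)-2\varepsilon}\,\mathfrak w_\varepsilon(B).\tag{3.3}$$
This includes the case $d=n$, where $H=1$. We will sum over $B$ one row and column at a time.

### 3.2. Three lemmas

**Lemma 3.2.** Let $A'=\bigoplus\mathbb Z/a_i$ with $a_{i+1}\mid a_i$, and let $x=(x_i)\in A'$. Suppose that the quotient of a finite abelian group $A$ by a cyclic subgroup is isomorphic to $A'/\langle x\rangle$. Then $e(A)\le e(A')\prod_i\gcd(x_i,a_i)$.

*Proof.* Let $\iota_j$ be the least index of a subgroup generated by $j$ elements. Thus $\iota_j(A')=a_{j+1}a_{j+2}\cdots$ and $e=\prod_{j\ge1}\iota_j$. Modulo the first $j-1$ summands of $A'$, the order of $x$ is at least $a_j/\gcd(x_j,a_j)$. Hence
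$$\iota_j(A)\le\iota_{j-1}(A'/\langle x\rangle)\le\iota_j(A')\gcd(x_j,a_j).$$
Now multiply over $j$. ∎

**Lemma 3.3.** Let $U'\subset U$ be rational subspaces of dimensions $j-1$ and $j\ge3$. Put $H'=H(U')$ and $\theta=H/H'$. Let $b_1,\dots,b_{j-1}$ be a basis of $M'=\Lambda\cap U'$, and let $B'$ be admissible on $U'$. Then, for $0<\eta<\varepsilon$, the sum over admissible extensions satisfies
$$\sum_{B|_{U'}=B'}\mathfrak w_\varepsilon(B)\ll\theta^{j-1}H'^{\,1+2\eta}\prod_i\Big(1+\frac{|b_i|}\theta\Big)\,\mathfrak w_{\varepsilon-\eta}(B').$$

*Proof.* Primed symbols refer to $B'$. Write $M=M'\oplus\mathbb Zu$. The extension $B$ is determined by $c=B(\cdot,u)|_{U'}$. Let $q$ be the order of $c$ modulo $\Sigma'$, and put $x=qc\in\Sigma'$.

Restriction to $U'$ maps $M^*$, $BM$ and $\Sigma$ onto $M'^*$, $B'M'+\mathbb Zc$ and $\Sigma'+\mathbb Zc$ respectively. It follows that $\tau\ge q\tau'$. It also follows that $A(B)$ maps with cyclic kernel onto
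$$(\Sigma'+\mathbb Zc)/(B'M'+\mathbb Zc)\cong A(B')/\langle x\rangle .$$
So Lemma 3.2 bounds $e(A(B))$ in terms of the class of $x$ in $A'=A(B')$. By the divisor bound, the sum of these bounds over all classes is $\ll e(A')|A'|^{1+\eta}$.

Fix $q$ and the class of $x$. Put $y=(1+\omega')^{-1}\omega(\cdot,\mathbf n)|_{U'}$, where $\mathbf n$ is a unit normal to $U'$ in $U$. The Schur complement formula gives $\delta=\delta'(1+|y|^2)$. As $x$ runs through its class, $y$ runs through a translate of the lattice
$$(q\theta)^{-1}(1+\omega')^{-1}B'M'.$$
By (3.1), the reciprocal covolume of this lattice is $(q\theta)^{j-1}\delta'\tau'H'/|A'|$. It has a basis with lengths $\ll|b_i|/\theta$.

The sum of a unit cube and the corresponding fundamental parallelepiped has volume $\ll\prod(1+|b_i|/\theta)$. So each unit cube contains
$$\ll\frac{(q\theta)^{j-1}\delta'\tau'H'}{|A'|}\prod_i\Big(1+\frac{|b_i|}\theta\Big)$$
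of the points $y$. Since $2(j-3/2)>j-1$, the same bound holds for $\sum_y(1+|y|^2)^{-(j-3/2)}$.

Summing over the classes and over $q$, we obtain
$$\sum_B\mathfrak w_\varepsilon(B)\ll\theta^{j-1}H'\prod_i\Big(1+\frac{|b_i|}\theta\Big)\,|A'|^\eta\,\mathfrak w_\varepsilon(B')\sum_qq^{-1-\varepsilon}.$$
Finally, $|A'|\ll\tau'H'^2\delta'$ by (3.1). ∎

Call a basis $u_1,\dots,u_d$ of $M$ *reduced* if the lengths $\lambda_i=|u_i|$ are non-decreasing and $\prod\lambda_i\ll H$. Such bases exist by Minkowski's theory. The dual basis then satisfies $|u_i^*|\ll1/\lambda_i$.

**Lemma 3.4.** If $d=2$ and $Q|_U\ne0$, then $\sum_B\mathfrak w_\varepsilon(B)\ll H^{1+\eta}$.

*Proof.* In a reduced basis, $B=\begin{pmatrix}a&x\\b-x&c\end{pmatrix}$. Here $a,b,c$ are fixed integers, not all zero, with $a,b\ll H$ and $c\ll H^2$. Put $g_0=\gcd(a,b,c)$ and write $x=x_1/q$ in lowest terms. Then
$$\tau\ge q,\qquad\delta=1+(x-b/2)^2/H^2,\qquad e(A(B))=\gcd(x_1,g_0),$$
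the last by the Smith normal form. So the sum is at most
$$\sum_qq^{-2-\varepsilon}\sum_{t\mid g_0}t\sum_{x\in(t/q)\mathbb Z}\Big(1+\frac{(x-b/2)^2}{H^2}\Big)^{-1/2-\varepsilon}.$$
If $(a,b)\ne(0,0)$, then $t\ll H$ and the inner sum is $\ll qH/t$. If $a=b=0$, non-degeneracy excludes $x=0$, and the remaining terms obey the same bound. The divisor bound finishes the proof. ∎

### 3.3. Proof of Proposition 3.1

For $d=1$, each $U$ carries at most one admissible form, and $\mathfrak w_\varepsilon(B)=1$. So (3.3) and (F5) suffice.

Suppose that $d=2$ and $Q|_U=0$. In the notation of Lemma 3.4, $A(B)=(\mathbb Z/x_1)^2$, and for $\gamma\in\Omega$ we have $\delta\asymp(x_1/qH)^2\gg1$. By (3.2) the summand is $\ll|x_1|^{3-n}q^{-n}H^{-n-2\varepsilon}$. This is summable because $n\ge5$.

In all remaining cases $Q|_U\ne0$, since $V$ has no totally isotropic subspace of dimension $3$. Fix a reduced basis of $M$, and let $E_i$ be the span of $u_1,\dots,u_i$.

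**Claim.** For each admissible $B$ there is a flag $U=U_d\supset\dots\supset U_2$, with $\dim U_j=j$, such that $U_j\supset E_{j-2}$, each $B|_{U_j}$ is non-degenerate, and $Q|_{U_2}\ne0$. In the coordinates given by the $u_i$, the flag can be taken from a finite set depending only on $d$.

Suppose $U_j$ has been chosen, with $j\ge3$, and put $B_j=B|_{U_j}$. Let $\ell$ range over the three-dimensional space $(U_j/E_{j-3})^*$. The restriction of $B_j$ to $\ker\ell$ is non-degenerate whenever
$$\ell(B_j^{-1}\ell)=Q(B_j^{-1}\ell)\ne0.$$
This quadratic form in $\ell$ is non-zero, again because $V$ has no totally isotropic subspace of dimension $3$. When $j=3$, the condition $Q|_{\ker\ell}\ne0$ excludes at most two further lines. So $\ell$ need only avoid the zeros of a non-zero polynomial of degree at most $4$. It can therefore be chosen with bounded integer coordinates. Taking $U_{j-1}=\ker\ell$ proves the claim.

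Fix one of these flags, and put $H_j=H(U_j)$ and $\theta_j=H_j/H_{j-1}$. The primitive form on $\Lambda\cap U_j$ with kernel $U_{j-1}$ has norm $1/\theta_j$. It is the restriction of a bounded combination of $u_{j-2}^*,\dots,u_d^*$. Hence $\theta_j\gg\lambda_{j-2}$.

Also, $\Lambda\cap U_{j-1}$ has a basis $u_1,\dots,u_{j-3},u',u''$ with bounded coordinates, in which $u'$ does not involve $u_d$. Thus $|u'|\ll\lambda_{d-1}$, $|u''|\ll\lambda_d$ and $H_{j-1}\ll H$. The product in Lemma 3.3 is therefore $\ll\lambda_{d-1}\lambda_d/\lambda_{j-2}^2$.

Apply Lemma 3.3 for $j=d,\dots,3$ and then Lemma 3.4, with $\eta$ small in terms of $\varepsilon$. The factors $\theta_j^{j-1}H_{j-1}=H_j^{j-1}/H_{j-1}^{j-2}$ telescope. Put $H_0=H(E_{d-2})\asymp\lambda_1\cdots\lambda_{d-2}$. Summing over the finitely many flags gives
$$\sum_B\mathfrak w_\varepsilon(B)\ll H^{d-1+\varepsilon/2}\prod_{i=1}^{d-2}\frac{\lambda_{d-1}\lambda_d}{\lambda_i^2}\ll H^{2d-3+\varepsilon/2}H_0^{-d}.$$

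This settles $d=n$, where $U=V$. For $d\le n-1$ we have $2n-2d+1\ge n-d+2$, and $H_0\ll H$. So by (3.3) the contribution of $U$ is
$$\ll H^{-(n-d+2)-\varepsilon}H_0^{-d-\varepsilon/2}.$$
This is summable by (F5), applied to the flags $E_{d-2}\subset U$. ∎

## 4. Averaging the kernel over the weight

For $g\in\pm G(\mathbb R)^0$ put
$$J_g(K)=\sum_{l>l_0}\frac{W(l/K)}l\int_{\mathbb D}\varphi(z)\psi_g(z)^{-l}dz .$$

**Proposition 4.1.** Uniformly for $K\ge1$ and for $g\ne1$ in a fixed compact subset of $\pm G(\mathbb R)^0$,
$$J_g(K)=\sum_{j=1}^{n-1}c_j(g,W)K^{-j}+O\big(\|W\|\varpi(g)K^{-n}\big),\qquad c_j(g,W)\ll\|W\|\varpi(g).$$

*Proof.* We may assume that $K$ is large. Call a quantity *negligible* if it is $O(\|W\|K^{-n})$.

**Step 1: passage to a quadric.** Let $\mathcal X=\{x\in V_{\mathbb R}:(x,x)=-1\}$. For normalised $Z=X+iY$, each $x\in\mathcal X$ has the form
$$x=(1+(x_\perp,x_\perp))^{1/2}(X\cos\vartheta+Y\sin\vartheta)+x_\perp,$$
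with $x_\perp$ in the positive definite space $\{X,Y\}^\perp$. The invariant measure is $d\vartheta\,dx_\perp$, and $|(x,Z)|^2=1+(x_\perp,x_\perp)$. Therefore
$$\int_{\mathcal X}(x,Z')^{-l}(x,\bar Z)^{-l}dx=C_l\big(-\tfrac12(Z',\bar Z)\big)^{-l},\qquad C_l=2\pi^{1+m/2}\frac{\Gamma(l-m/2)}{\Gamma(l)}.$$
Indeed, this is a direct calculation for $Z'=Z$, and both sides are holomorphic in $Z'$ and antiholomorphic in $Z$ on the cone over $\mathbb D$.

Taking $Z'=gZ$ gives $J_g(K)=\int_{\mathcal X}k(x,gx)\,dx$, where
$$k(x,x')=\sum_l\frac{W(l/K)}{l\,C_l}\int\varphi(z)e^{-l\Phi}dz,\qquad\Phi=\operatorname{Log}\big((x,Z)(x',\bar Z)\big).$$
Here $\Re\Phi\ge0$ and $|\Im\Phi|\le\pi$. The region $|(x,Z)|>2$ contributes an exponentially small amount. So we may insert a fixed cutoff $\chi\in C_c^\infty(\mathcal X)$ in the $x$-integral.

**Step 2: expansion of $k$.** We claim that, for $x,x'$ in a compact set and $v=K(x'-x)$,
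$$k(x,x')=\sum_{i=0}^{n-1}K^{-i}k_i(x,v)+\text{negligible}.\tag{4.1}$$
Here the $k_i$ are independent of $K$ and smooth on $\mathcal X\times V_{\mathbb R}$. They and their derivatives decay rapidly in $v$, with each bound controlled by finitely many derivatives of $W$.

Put $\Upsilon=K^{1/100}$. By Poisson summation, the sum over $l$ equals
$$\int W(t)\,C_{tK}^{-1}e^{-tK\Phi}\,\frac{dt}t$$
up to a negligible error. Integration by parts shows that this is negligible unless $|\Phi|\le\Upsilon/K$. By the coordinates in Step 1, that condition forces $|x_\perp|$ and $|x'-x|$ to be $\ll(\Upsilon/K)^{1/2}$. So we may assume $|v|\ll(\Upsilon K)^{1/2}$.

Rotate $Z$ so that $(x,Y)=0$ and $(x,X)<0$. Then $X=cx+u$, with $u\perp x,Y$ and $c=(1+(u,u))^{1/2}$. For fixed $x$, the pair $(Y,u)$ gives smooth coordinates on $\mathbb D$. Since $\mathbb D$ is contractible, a smooth orthonormal frame lets us regard $u$ as an element of $\mathbb R^m$. By the previous paragraph we may restrict to $|u|\ll(\Upsilon/K)^{1/2}$.

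In these coordinates,
$$e^\Phi=(1+|u|^2)\Big(1-\frac{(v,x)}K-\frac{(v,u-iY)}{cK}\Big),\qquad(v,x)=-\frac{(v,v)}{2K}.\tag{4.2}$$
Write $K\Phi=i(v,Y)+\Psi$. Then $\Re\Psi\ge0$. Moreover, $\Psi$ and all its $Y$-derivatives are
$$\ll K|u|^2+|u||v|+|v|^2/K\ll\Upsilon.$$

The vector $y=tY$ ranges over an open cone in $x^\perp$. So, up to a negligible error,
$$k(x,x')=\int_{x^\perp}\int_{|u|\ll(\Upsilon/K)^{1/2}}a(x,y,u)\,C_{tK}^{-1}\,e^{-i(v,y)-t\Psi}\,du\,dy.$$
The amplitude $a$ is smooth, compactly supported in $(y,u)$, and independent of $K$. By (4.2), the projection of $v$ to $x^\perp$ has length $\asymp|v|$. Each integration by parts in $y$ therefore gains $\Upsilon/|v|$. So $k(x,x')$ is negligible for $|v|>\Upsilon^2$.

For $|v|\le\Upsilon^2$, put $\lambda=K^{-1/2}$ and $u=\lambda w$. By (4.2), $\Psi$ is a power series in $\lambda$ with constant term $|w|^2$. Its $j$-th coefficient is a polynomial in $(w,v)$ of size at most $(C\Upsilon^4)^j$.

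Expand $e^{-t(\Psi-|w|^2)}$, $a(x,y,\lambda w)$ and $\lambda^mC_{tK}^{-1}$ to order $3n$ in $\lambda$. Then extend the Gaussian $w$-integrals to $\mathbb R^m$. Both steps have negligible error. Odd powers of $\lambda$ vanish by the symmetry $(\lambda,w)\mapsto(-\lambda,-w)$.

The coefficient of $K^{-i}$ is $\int_{x^\perp}P_i(x,y,v)e^{-i(v,y)}dy$, where $P_i$ is a polynomial in $v$ with smooth coefficients of compact support in $y$. Multiply it by a cutoff in $(v,x)$ that equals $1$ near $0$. By (4.2) this changes nothing for $|v|\le\Upsilon^2$, and the resulting function $k_i$ decays rapidly in all directions of $v$. The terms with $i\ge n$ are negligible. For $|v|>\Upsilon^2$, both sides of (4.1) are negligible. This proves (4.1).

**Step 3: integration over $x$.** Put $T=1-g$. Thicken $\mathcal X$ radially with a smooth bump function. By (4.1), up to a negligible error $J_g(K)$ is a sum over $0\le i<n$ of terms
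$$K^{-i}\int_{V_{\mathbb R}}\tilde k_i(x,KTx)\,dx.$$
Here $\tilde k_i$ is smooth, compactly supported in the first variable, and rapidly decreasing in the second.

Write $x=x_1+x_2$, with $x_1\in\ker T$ and $x_2$ in its Euclidean orthogonal complement. Expand $\tilde k_i(x_1+x_2,\cdot)$ in powers of $x_2$ of degree less than $n-d$.

After rescaling $x_2$, a term of degree $b$ contributes $K^{-i-d-b}$ times a constant. That constant is
$$\ll\|W\|\,s_d^{-b}/(s_1\cdots s_d)\ll\|W\|\varpi(g).$$
The Taylor remainder contributes
$$\ll\|W\|\int_{\mathbb R^d}|x_2|^{n-d}(1+K|Tx_2|)^{-n-1}dx_2\ll\|W\|\varpi(g)K^{-n}.$$
Since $d\ge1$, there is no constant term. ∎

**Proposition 4.2.** Let $h$ be bi-$\mathcal K$-invariant, with $|h(\gamma)|\le e(\gamma)N(\gamma)^{-a}$. Assume $a>n-1$ for the sign $+$ below, and $a>n$ for the sign $-$. Then $\|h\|_1\ll1$, and for $K\ge1$,
$$\langle(\pm1)^l\hat h(F)\rangle_K=\sum_{j=0}^{n-1}c_j^\pm K^{-j}+O(\|W\|K^{-n}).$$
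Here $c_j^\pm\ll\|W\|$, $c_0^+=h(1)\widetilde W(0)$ and $c_0^-=0$.

*Proof.* There are $O(N^\varepsilon)$ double cosets with $N(\gamma)=N$, so (2.2) gives $\|h\|_1\ll1$.

If two elements of a coset $\Gamma\gamma$ have norm at most $X$, their quotient is an integral matrix of norm $O(X^2)$. So $\sum\|\gamma\|^{-l_0}\ll1$ uniformly over each coset. Hence (2.1) extends to $h$. Since $\psi_{-\gamma}=-\psi_\gamma$, the average equals
$$\Big(\int\varphi\Big)^{-1}\sum_{\gamma\in G(\mathbb Q)^+}h(\gamma)J_{\pm\gamma}(K).$$

Outside a large compact set, (F4) gives $J_{\pm\gamma}(K)\ll\|W\|2^{-K}\|\gamma\|^{-l_0}$, and these terms are absorbed in the error. Inside it, apply Propositions 4.1 and 3.1. For the sign $+$, note that $\operatorname{rank}(1-\gamma)\le n-1$, because $n$ is odd and $\det\gamma=1$.

The identity occurs only for the sign $+$. By Poisson summation it contributes $h(1)\widetilde W(0)+O(\|W\|K^{-n})$. ∎

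## 5. Proof of Theorem 3

Let $k\in\{1,2\}$, let $0<\eta<1/100$, and suppose $|\alpha_i|\le\eta$. Put $\sigma=(n-1)/k+3\eta$ and
$$\mathcal M_\alpha^\pm(s,K)=\Big\langle(\pm1)^l\hat f(F)\prod_{i=1}^k\xi_F(s+\alpha_i)\Big\rangle_K.$$
We use both signs for $k=1$, and only the sign $+$ for $k=2$. These functions vanish for $K\le1$. For fixed $K$ they are entire in $s$, and they are bounded in vertical strips by (F3) and the Phragmén–Lindelöf principle. The functional equation gives
$$\mathcal M^{\pm}_\alpha(-s,K)=\mathcal M^{\pm(-1)^k}_{-\alpha}(s,K).\tag{5.1}$$

**Step 1: an expansion for $\sigma-\eta\le\Re s\le\sigma$.** Expand $\hat f\prod_iL(\frac12+s+\alpha_i)$ as a Dirichlet series of Hecke functions. Its term of level $a$ has supremum $\ll R^\sigma a^{-1/2-(n-1)/k-\eta/2}$. By (2.3), the series converges in $L^1$ to a function $h$ with
$$|h(\gamma)|\ll R^\sigma e(\gamma)N(\gamma)^{-(n-1)/2-(n-1)/k-\eta/2}.$$
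The exponent of $1/N(\gamma)$ exceeds $n-1$ for $k=2$, and exceeds $n$ for $k=1$. So Proposition 4.2 applies.

Stirling's formula gives
$$\prod_i\frac{\Gamma(l-r+1+s+\alpha_i)}{\Gamma(l-r+1)}=l^{ks+\alpha_*}\Big(\sum_{j<n}p_j(s,\alpha)l^{-j}+O\big((1+|s|)^Cl^{-n}\big)\Big),$$
with polynomials $p_j$ and $p_0=1$. For $|s|>l^{1/4}$ this holds trivially if $C$ is large.

Bound the contribution of the remainder using $|\hat h(F)|\le\|h\|_1\ll R^\sigma$. To the other terms apply Proposition 4.2, with the weights $x^{ks+\alpha_*-j}W(x)$. For $K\ge1$ we obtain
$$\mathcal M^\pm_\alpha(s,K)=\sum_{j=0}^{n-1}C_j^\pm(s)K^{ks+\alpha_*-j}+O\big(R^\sigma(1+|s|)^CK^{\Re(ks+\alpha_*)-n}\big).\tag{5.2}$$
Here $C_j^\pm(s)\ll R^\sigma(1+|s|)^C$, and
$$C_0^+(s)=\mathcal I_f(s+\alpha_1,\dots,s+\alpha_k),\qquad C_0^-(s)=0.$$

**Step 2: removing the polynomial terms.** The operator $K\partial_K$ replaces $W$ by $-xW'(x)$. So every $K\partial_K$-derivative of $\mathcal M_\alpha^\pm$ has an expansion of the form (5.2). Integrating these expansions and comparing coefficients shows that they arise by termwise differentiation. Put
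$$\Pi(s,v)=\prod_{j=0}^{n-1}(v-ks-\alpha_*+j)(v+ks+\alpha_*+j).$$

The operator $\Pi(s,K\partial_K)$ annihilates the sum in (5.2). By (5.1), it also annihilates the corresponding sum on $\Re s=-\sigma$. Since $k\sigma+k\eta-n\le-1+8\eta$, on both lines $\Re s=\pm\sigma$ we have
$$e^{s^2}\,\Pi(s,K\partial_K)\mathcal M^\pm_\alpha(s,K)\ll R^\sigma K^{-1+8\eta}.\tag{5.3}$$
By the maximum principle, (5.3) holds throughout $|\Re s|\le\sigma$. The same is true after applying any further power of $K\partial_K$. Without $\Pi$, the same argument gives $e^{s^2}\mathcal M_\alpha^\pm\ll R^\sigma K^n$ in the strip.

**Step 3: identifying the main terms.** For $\Re v>n$ define
$$\mathcal Z(s,v)=\int_0^\infty\mathcal M_\alpha^\pm(s,K)K^{-v}\frac{dK}K.$$
By (5.3), the function $\mathcal F=\Pi\mathcal Z$ extends holomorphically to $|\Re s|<\sigma$, $\Re v>-1+8\eta$. For $-1+9\eta\le\Re v\le n+1$ and every $j$, we have $\mathcal F(0,v)\ll_jR^\sigma(1+|v|)^{-j}$.

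For $\sigma-\eta<\Re s<\sigma$, formula (5.2) shows that $\mathcal Z(s,\cdot)$ has residue $C_0^\pm(s)$ at $v=ks+\alpha_*$. Thus
$$\mathcal F(s,ks+\alpha_*)=C_0^\pm(s)\,\partial_v\Pi(s,ks+\alpha_*).$$
The left side is holomorphic for $-1/10<\Re s<\sigma$. The right side is meromorphic there by Lemma 2.1. So the identity persists in that strip.

Suppose $\alpha_*\neq0$ and take $s=0$. In $\Re v\ge-1+9\eta$, the only possible poles of $\mathcal Z(0,v)$ are simple poles at $v=\pm\alpha_*$. We have just shown that the residue at $\alpha_*$ is $C_0^\pm(0)$. By (5.1), for the sign $+$ the residue at $-\alpha_*$ is $\mathcal I_f(-\alpha)$ if $k=2$, and $0$ if $k=1$.

Apply Mellin inversion and move the contour to $\Re v=-1+9\eta$. On that line $|\Pi(0,v)|\gg_\eta1$, uniformly in $\alpha$. So the remaining integral is $O(R^\sigma K^{-1+9\eta})$. This proves Theorem 3 for $\alpha_*\ne0$, and the remaining case follows by continuity. ∎

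## 6. Mollification

### 6.1. The mollified moments

Take $W\ge0$ with $\widetilde W(0)=1$. Fix $\rho>m+1$, and put $y=K^{1/\rho}$ and $\mathcal L=\log y$. Let $P$ be a real polynomial divisible by $x^{10}$. Writing $1/L(s,F)=\sum\mu_F(q)q^{-s}$, define
$$\mathfrak m_F=\sum_{q\le y}\frac{\mu_F(q)}{\sqrt q}\,P'\Big(\frac{\log(y/q)}{\log y}\Big).$$
Let $\phi$ be a real polynomial in $t_S$, and write $\bar\phi=\int\phi\,d\mu_S$.

Theorem 3 applies to $\phi\mathfrak m$ with $R\ll y$, and to $\phi\mathfrak m^2$ with $R\ll y^2$, after division by $O(y^\varepsilon)$. In both cases the error is $O(y^{m+1}K^{-1+\varepsilon})=o(1)$.

To evaluate the main terms, take $\alpha=a/\mathcal L$ and $\beta=b/\mathcal L$, with $|a|=1$ and $|b|=2$. Let $\widehat P(u)\ll|u|^{-11}$ be the Laplace transform of $P$. On the support of $\mu$,
$$\mathfrak m=\frac1{2\pi i}\int_{\Re u=\mathcal L}\frac{e^uu\widehat P(u)}{L(\frac12+u/\mathcal L)}\,du.$$
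Insert Lemma 2.1 and move the contours to $\Re u=3$.

For $\Re w\ge1$ we have
$$\zeta(1+w/\mathcal L)\ll\mathcal L,\qquad\zeta(1+w/\mathcal L)^{-1}\ll|w|^2/\mathcal L.$$
These follow from the Laurent expansion when $|w|/\mathcal L$ is small, and from absolute convergence otherwise. By dominated convergence we may therefore replace each $\zeta(1+w/\mathcal L)$ by $\mathcal L/w$, and $\mathcal A_\phi$ by $\bar\phi$. Uniformly in $a$ and $b$, this gives
$$\mathcal I_{\phi\mathfrak m}(\alpha)\to\frac{\bar\phi}{2\pi i}\int e^u\widehat P(u)\frac{a+u}2\,du=\frac{\bar\phi}2\big(P'(1)+aP(1)\big)$$
and
$$\mathcal I_{\phi\mathfrak m^2}(\alpha,\beta)\to\frac{\bar\phi}{4(a+b)}\iint\frac{\prod_{j=1}^2e^{u_j}\widehat P(u_j)(a+u_j)(b+u_j)}{u_1+u_2}\,\frac{du_1du_2}{(2\pi i)^2}.$$

Since $(u_1+u_2)^{-1}=\int_0^\infty e^{-x(u_1+u_2)}dx$, the double integral equals
$$\int_0^1\big(P''+(a+b)P'+abP\big)^2dx.$$
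Its integrand is
$$(P''-a^2P)(P''-b^2P)+(a+b)\frac d{dx}\big[(P'+aP)(P'+bP)\big].$$

Put $E(a)=e^{\rho a}(P'(1)+aP(1))$. Since $K^\alpha=e^{\rho a}$, Theorem 3 now yields
$$\langle\phi\,\mathfrak m\,\xi(\alpha)\rangle_K\to\tfrac12\bar\phi\,E(a),$$
$$\langle\phi\,\mathfrak m^2\xi(\alpha)\xi(\beta)\rangle_K\to\frac{\bar\phi}4\sum_\pm E(\pm a)E(\pm b)+\frac{\bar\phi}2\int_0^\rho\!\!\int_0^1\cosh((a+b)t)(P''-a^2P)(P''-b^2P)\,dx\,dt.$$

Let $X_F=\mathcal L^{-j}\xi_F^{(j)}(0)\,\mathfrak m_F$, which is real. Cauchy's formula on the circles $|a|=1$ and $|b|=2$ gives
$$\langle\phi X\rangle_K\to\tfrac12\bar\phi\,E_j,\qquad\langle\phi X^2\rangle_K\to\tfrac12\bar\phi\,(E_j^2+V_j),\tag{6.1}$$
where
$$E_j=\rho^jP'(1)+j\rho^{j-1}P(1),\qquad V_j=\int_0^\rho\!\!\int_0^1\big(t^jP''(x)-j(j-1)t^{j-2}P(x)\big)^2dx\,dt.$$

The vectors $t_S(F)$ lie in a fixed compact set. Taking $\phi=1$ shows that $\langle X^2\rangle_K$ is bounded, and hence so is $\langle|X|\rangle_K$. By Weierstrass approximation, (6.1) therefore holds for every continuous $\phi$.

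### 6.2. Proof of Theorem 1

Take a continuous $\phi$ with $0\le\phi\le\mathbf 1_{\mathcal N}$. By (6.1) and the Cauchy–Schwarz inequality,
$$\liminf_{K\to\infty}\big\langle\mathbf 1\{t_S(F)\in\mathcal N,\ \xi_F^{(j)}(0)\ne0\}\big\rangle_K\ge\frac{\bar\phi}2\cdot\frac{E_j^2}{E_j^2+V_j}.$$
By the functional equation, only weights $l\equiv j\pmod2$ contribute. By (F4), these carry asymptotically half of all forms.

Now use $w_F\le1$, and pass to the limit in the fixed test functions:

- let $\int\varphi$ tend to $\operatorname{vol}(\Gamma\backslash\mathbb D)$;
- let $\bar\phi$ tend to $\mu_S(\mathcal N)$;
- let $W$, up to normalisation, increase to $x^{m+1}\mathbf 1_{(1,2)}$.

Since $l\,d_l$ is asymptotic to a constant times $l^{m+1}$, we obtain an unweighted count over $K<l\le2K$. Summing dyadically, we find that among the forms of weight $l\equiv j\pmod 2$, those with $t_S(F)\in\mathcal N$ and $\xi_F^{(j)}(0)\ne0$ have lower density at least
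$$\mu_S(\mathcal N)\,\frac{E_j^2}{E_j^2+V_j}.\tag{6.2}$$

We may let $\rho$ tend to $m+1$ in (6.2). By approximating $P''$ in $L^2[0,1]$, we may also use any smooth $P$ with $P(0)=P'(0)=0$.

For $j=0$ take $P=x^2/2$. Then $E_0=1$ and $V_0=\rho$, so the quotient in (6.2) is $1/(\rho+1)$. As $\xi_F(0)=L(\frac12,F)$, this proves (a).

For $j=1$ take $P''=\rho+1-x$. Then
$$E_1=\int_0^1(P'')^2dx=\frac{(\rho+1)^3-\rho^3}3,\qquad V_1=\frac{\rho^3E_1}3.$$
The quotient is $1-\rho^3/(\rho+1)^3$. For odd $l$ we have $\xi_F'(0)=L'(\frac12,F)$, which proves (b). The factor $\mu_S(\mathcal N)$ in (6.2) gives (d).

For large $j$ take $P=\cosh(jx/\rho)-1$. Then $E_j\gg_\rho j\rho^je^{j/\rho}$. With $t=\rho w$, the function being squared in $V_j$ is
$$(\rho w)^{j-2}\big[(j-j^2(1-w^2))\cosh(jx/\rho)+j(j-1)\big].$$
We have
$$\int_0^1w^{2j-4}\big(j-j^2(1-w^2)\big)^2dw\ll j,\qquad\int_0^1\cosh^2(jx/\rho)\,dx\ll_\rho\frac{e^{2j/\rho}}j.$$
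Hence $V_j\ll_\rho\rho^{2j}e^{2j/\rho}$, and $V_j/E_j^2\ll_\rho j^{-2}$. Applying (6.2) with $j$ and $j-1$ covers both parities and proves (c). ∎

### 6.3. Proof of Corollary 2

Choose a finite set $S$ and compact open subgroups $\mathcal K'_p$ such that $\mathcal K'\subset\prod_{p\in S}\mathcal K_p'\times\prod_{p\notin S}\mathrm{SO}(\Lambda_p)$. Choose an open set $\mathcal N$ of positive measure consisting of tempered parameters whose unramified principal series are irreducible. Theorem 1(d) gives $\gg K^{m+1}$ forms of even weight at most $K$ with $t_S(F)\in\mathcal N$ and $L(\frac12,F)\ne0$. They generate mutually orthogonal cuspidal representations.

An unramified principal series has a non-zero vector fixed by any given compact open subgroup, because the inducing character is trivial on compact subgroups. So each of these representations contains a holomorphic eigenform of level $\mathcal K'$. Its Euler factors at $S$ are finite and non-zero at $1/2$, so its partial $L$-function does not vanish there. The total dimension in weights at most $K$ is $O(K^{m+1})$. ∎
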